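\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=14cm,textheight=22cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmi}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dlog}{d\log}
\newcommand{\et}{\mathrm{et}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
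\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\title{Perfectoid integral models of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take any formal model of the minimal compactification, or of a smooth toroidal compactification, of an arbitrary Shimura variety at an arbitrary prime $p$, and normalize it in the principal levels $p^n$. We prove that, modulo $p$, the map from level $n+k+c$ to level $n$ factors through the $k$-th power of Frobenius, with $c$ independent of $n$ and $k$. In particular, the limit of the tower is a perfectoid formal scheme. We deduce that ample line bundles and their cuspidal subsheaves have no higher cohomology at infinite level, integrally and modulo every power of $p$.
\end{abstract}

\section*{Introduction}

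Let $p$ be any prime and $C=\mathbb{C}_p$, with valuation $v(p)=1$ and maximal ideal $\m\subset\OO_C$. We choose an isomorphism $\mathbb{C}\cong C$, compatible powers $p^r\in C$ for $r\in\Q$, and compatible roots of unity, by means of which we omit Tate twists. Almost mathematics refers to $\m$.

Let $(\mathbf{G},X)$ be a Shimura datum and $K=K^pK_p$ a neat level. We fix a faithful representation with $K_p\subset \GL_r(\Z_p)$, and write $K_p(n)\subset K_p$ for the kernel of reduction modulo $p^n$. Let $\Sh_K^*$ be the minimal compactification of the Shimura variety, and $\Sh_K^{\tor}$ a smooth projective toroidal compactification with strict normal crossings boundary. By a \emph{model} we mean a quasi-compact admissible formal $\OO_C$-scheme $\X$ whose generic fiber is an open subspace of the analytification of $\Sh^*_K$ or of $\Sh_K^{\tor}$. No condition is imposed on its singularities. Let $\X_n\to\X$ be the normalization of $\X$ in $\Sh_{K^pK_p(n)}$, and let $\X_\infty=\varprojlim_n\X_n$, the limit being taken in $p$-adic formal schemes.

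For the Katz--Mazur models of the modular curve, Lurie \cite{Lur} and Rodr\'iguez Camargo \cite{RC1} proved that the limit is a \emph{perfectoid formal scheme}: it is covered by formal spectra of $p$-torsion free rings $R$ for which the Frobenius $R/p^{1/p}\to R/p$ is bijective. Lurie's form of the result is a statement at finite level, namely that each transition map factors through Frobenius modulo $p$. Our main theorem gives both statements for all Shimura varieties and all models, the second one up to a bounded shift of the level.

\begin{thmi}\label{thm1}
Let $\X$ be a model. There is an integer $c$ such that, for all $n,k\geq 0$, the transition map $\X_{n+k+c}/p\to\X_n/p$ factors uniquely through the $k$-th power of the absolute Frobenius
\[
\varphi^k:\X_{n+k+c}/p\longrightarrow \X_{n+k+c}/p^{1/p^k}.
\]
In particular, $\X_\infty$ is a perfectoid formal scheme, and its generic fiber is the tilde limit of the generic fibers of the $\X_n$.
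\end{thmi}

The statement at infinite level descends to discretely valued bases.

\begin{thmi}\label{thm2}
Let $L\subset C$ be a finite extension of $\Q_p$ containing the reflex field, and let $\X$ be a model defined over $\OO_L$. The limit of the normalizations of $\X$ in $\Sh_{K^pK_p(n),L(\mu_{p^n})}$ is a perfectoid formal scheme. If $(\mathbf{G},X)$ is of Hodge type, so is the limit of its normalizations in $\Sh_{K^pK_p(n),L}$.
\end{thmi}

Since the Katz--Mazur models are normal, the main theorem of \cite{RC1} is the case $\mathbf{G}=\GL_2$, with $\X$ the completion of $X(N)$.

In higher dimension most earlier results concern generic fibers. Perfectoidness at infinite level is due to Scholze \cite{Sch15} in the Hodge type case, and to Shen \cite{She} and Hansen--Johansson \cite{HJ} in the abelian and pre-abelian cases. For general data and all sufficiently large $p$, it was proved recently by Partofard \cite{Par} for proper Shimura varieties and by Nath \cite{Nat} for minimal compactifications. The limits in \cite{HJ,Par,Nat} are taken as diamonds. For all data and all $p$, He \cite{He1} proved that the completed stalks are perfectoid. On the integral side, Pilloni--Stroh \cite{PS} obtained perfectoid models of Siegel varieties after a blow-up adapted to the Hodge--Tate map. Boxer--Pilloni \cite[\S4.4]{BP} discuss these modified models in the Hodge type case, and leave open whether the model of the minimal compactification is perfectoid. Theorem \ref{thm1} shows that it is. It also shows that no blow-up is needed: it applies, for instance, to the Faltings--Chai models themselves.

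A general model has no moduli interpretation, so we cannot compute deformation rings as in \cite{RC1}. Our input from $p$-adic Hodge theory is the surjectivity of the geometric Sen map, due to Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC3}. The proof has three parts.
\begin{itemize}
\item At the generic points of the special fibers, we compute the ramification of a suitably distorted congruence tower up to an arbitrarily small error. This is a quantitative form, for these points, of He's link between Sen operators and differentials \cite{He1}.
\item We construct $p$-th roots globally. A function has a $p$-th root as a section of the \'etale sheaf $\OO^+/p^{1/p}$. We multiply this section by a cohomology class of top degree, lift the product to characteristic zero by Artin vanishing, and take its Hodge--Tate differential form. This plays the role of the Cartier operator. By the maximum principle, the result only has to be checked at the points of the first part. The idea of testing perfectoidness in codimension one comes from \cite{Lur} and \cite{He2}, where regularity assumptions are needed.
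\item On the minimal compactification this construction only applies to cuspidal functions. We apply it to each boundary stratum and glue, using that unions of strata are seminormal.
\end{itemize}

As an application we extend the vanishing theorem of \cite{RC1} in positive weight. Let $\mathcal{I}\subset\OO_{\X_\infty}$ be the $p$-adic completion of the direct limit of the ideals of functions on $\X_n$ which vanish on the boundary of the generic fiber.

\begin{thmi}\label{thm3}
Let $\X$ be a projective model of $\Sh_K^*$ or $\Sh_K^{\tor}$, let $\LL$ be the pullback to $\X_\infty$ of an ample line bundle on $\X$, and let $\mathcal{F}=\LL$ or $\LL\otimes\mathcal{I}$. For all $i,s\geq1$ we have
\[
H^i(\X_\infty,\mathcal{F})=H^i(\X_\infty,\mathcal{F}/p^s)=0,\qquad H^0(\X_\infty,\mathcal{F})/p^s=H^0(\X_\infty,\mathcal{F}/p^s).
\]
\end{thmi}

These are exact equalities, not only almost equalities. For example, on the normalized minimal compactification of the Siegel variety at infinite level, every scalar modular form or cusp form modulo $p^s$ of weight $\geq 1$ lifts to characteristic zero. We do not treat the negative weights or the duality theorem of \cite{RC1}.

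The paper is organized as follows. Section \ref{sec1} contains the ramification estimates. In Section \ref{sec2} we construct $p$-th roots in towers with surjective Sen map. Section \ref{sec3} proves an almost vanishing theorem on perfectoid spaces, which is needed both for the minimal compactification and for Theorem \ref{thm3}. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec4}, and Theorem \ref{thm3} in Section \ref{sec5}.

\section{Ramification at the Shilov points}\label{sec1}

\subsection*{Differentials and Kummer extensions}

We use the following standard facts, cf.\ \cite[Ch.~5--6]{BGR}. A reduced $C$-affinoid of pure dimension $d$ has finitely many Shilov points, and the supremum norm is the maximum over these points. They lie on no nowhere dense Zariski closed subset. For a finite surjection of such affinoids, the Shilov points of the source are the preimages of those of the target.

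Let $d\geq1$, and call \emph{divisorial} the completed residue field $F$ at a Shilov point. Finite extensions of $F$ are divisorial, and have no defect and ramification index one. We can choose \emph{coordinates} $t_1,\dots,t_d\in\OO_F^\times$, coming from the local ring of the point, which lift a separating transcendence basis of the residue field $\widetilde F$. Then $F$ is finite unramified over the completion of $C(t_1,\dots,t_d)$ for the Gauss norm. The $p$-adic completion $\Omega_F^+$ of $\Omega^1_{\OO_F/\OO_C}$ is free on the $\dlog t_i$. For $F'/F$ finite, let $\delta(F'/F)$ be the valuation of the determinant of $\Omega_F^+\otimes\OO_{F'}\to\Omega^+_{F'}$. It is additive in towers.

\begin{lem}\label{kummer}
Let $F$ be divisorial, $f\in\OO_F$ and $u,u_1,\dots,u_d\in\OO_F^\times$.
\begin{enumerate}
\item If $df\in p^r\Omega_F^+$ with $0\leq r\leq 1$, then $f$ is a $p$-th power modulo $p^r$.
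\item If $u$ is a $p$-th power modulo $p^r$ with $0\leq r\leq \frac{p}{p-1}$, then $\delta(F(u^{1/p})/F)\leq 1-\frac{p-1}{p}r$.
\item If $\dlog u\in p^N\Omega_F^+$ for an integer $N\geq3$, then $\delta(F'(u^{1/p})/F')\leq p^{2-N}$ for every finite extension $F'/F$.
\item If $\dlog u_1\wedge\dots\wedge\dlog u_d\in p^e\bigwedge^d\Omega^+_F$ with $e\geq 0$, then
\[
\delta(F(u_1^{1/p},\dots,u_d^{1/p})/F)\leq d-\tfrac12\min(1,e/d).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $F^{(k)}\subset F$ be the unramified extension of the completion of $C(t_1^{p^k},\dots,t_d^{p^k})$ with residue field $\widetilde F^{p^k}$. Then
\[
\OO_F=\bigoplus_{0\leq\alpha_i<p^k}\OO_{F^{(k)}}t^\alpha,\qquad d\OO_{F^{(k)}}\subset p^k\Omega_F^+,\qquad \OO_{F^{(k)}}/p=\widetilde F^{p^k}\otimes_{\overline{\mathbb{F}}_p}\OO_C/p .
\]
By the last equality, every element of $\OO_{F^{(k+1)}}$ is a $p$-th power in $\OO_{F^{(k)}}/p$. If $f=\sum f_\alpha t^\alpha$ satisfies $df\equiv0\bmod p^r$ with $r\leq k$, then $\alpha_if_\alpha\equiv0\bmod p^r$ for all $i$ and $\alpha$. Taking $k=1$ gives (1).

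For (2), we may assume that $F'=F(u^{1/p})$ has degree $p$. Then $\OO_{F'}=\OO_F[z]$ for a lift $z$ of a generator of the residue extension. Hence
\[
\delta(F'/F)=\sum_{\sigma\neq1}v(\sigma z-z)\leq\sum_{\sigma\neq 1}v(\sigma w-w)\quad\text{for every }w\in\OO_{F'}.
\]
If $u\equiv a^p\bmod p^r$, then $w=p^{-r/p}(u^{1/p}-a)$ is integral and $v(\sigma w-w)=\frac1{p-1}-\frac rp$. This proves (2).

For (3), the decomposition with $k=N$ shows that $u$ is congruent modulo $p^3$ to some $u'\in\OO_{F^{(N-2)}}$. Suppose that $u'=a^p+p^rf$ with $a,f\in\OO_{F^{(k+1)}}$, and write $f\equiv g^p\bmod p$ with $g\in\OO_{F^{(k)}}$. Then $u'\equiv(a+p^{r/p}g)^p\bmod p^{1+r/p}$. We start with $r=0$ and repeat this $N-2$ times. We find that $u$ is a $p$-th power modulo $p^r$ in $\OO_F$, with $r=\frac p{p-1}(1-p^{2-N})$. Now apply (2) over $F'$.

For (4), the theory of elementary divisors gives a primitive vector $(a_i)\in\OO_F^d$ with $\sum a_i\dlog u_i\in p^{e/d}\Omega_F^+$. Say that $a_d$ is a unit. By (2), adjoining each of $u_1^{1/p},\dots,u_{d-1}^{1/p}$ contributes at most $1$ to $\delta$. In the resulting field $\dlog u_1,\dots,\dlog u_{d-1}$ are divisible by $p$, so $\dlog u_d$ is divisible by $p^{\min(1,e/d)}$. We conclude by (1) and (2).
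\end{proof}

\subsection*{The Hodge--Tate and Sen maps}

Let $\FF$ be a completed algebraic closure of $F$, and let $\kappa(u):\Gal_F\to\Z_p$ be the Kummer character of $u\in F^\times$. The completion $F_t$ of $F(t_1^{1/p^\infty},\dots,t_d^{1/p^\infty})$ is perfectoid, and the characters $\gamma_i=\kappa(t_i)$ identify its Galois group $\Delta$ with $\Z_p^d$. We have $\OO_{F_t}=\OO_F\oplus Q$, where $Q$ is the completed sum of the nontrivial eigenspaces. The $\Delta$-cohomology of $Q$ and of $Q/p^s$ is killed by $p$. By almost purity we get isomorphisms
\[
\HT:H^j(\Gal_F,\FF)\xrightarrow{\ \sim\ }\textstyle\bigwedge^j\Omega_F^+[1/p],
\]
which are compatible with products and send $\gamma_i$ to $\dlog t_i$. Moreover,
\begin{equation}\label{integrality}
\HT\big(H^j(\Gal_F,\OO_\FF)\big)\subset\textstyle\bigwedge^j\Omega^+_F .
\end{equation}
These maps are the specializations of the Hodge--Tate maps $\HT:H^j(Y_{\mathrm{proet}},\widehat\OO)\to H^0(Y,\Omega^j_Y)$ of a smooth rigid space $Y$, and $\HT(\kappa(u))=\dlog u$ for every $u$; see \cite[Prop.~3.23, Lem.~3.24]{SchS}.

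Let $G$ be a compact $p$-adic Lie group of dimension $h$, with Lie algebra $\g$. A decreasing sequence of open subgroups $G_n$ is \emph{standard} if there is a lattice $\Lambda\subset\g$ with $G_n=\exp(p^n\Lambda)$ for large $n$. Two standard sequences contain one another after a bounded shift of the index. Standard sequences induce standard sequences on closed subgroups and on quotients. For $\lambda\in\Lambda^\vee$, the Campbell--Hausdorff formula shows that
\[
\chi_\lambda=\lambda\circ p^{-n}\log:G_n\longrightarrow\Z/p^s
\]
is a homomorphism as soon as $n-s$ is large enough.

Let $Y$ be a smooth affinoid of pure dimension $d$, and let $Y_\infty\to Y$ be a pro-\'etale $G$-torsor. Its geometric Sen map is a morphism $\theta:\g^\vee\otimes\widehat\OO\to\Omega^1_Y\otimes\widehat\OO$ over $Y_\infty$. It commutes with pullback in $Y$ and pushout in $G$, and it has a logarithmic version with the same properties \cite[Thm.~1.0.3, 1.0.4]{RC2}.

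We recall its value at a geometric point $y$ of $Y_\infty$ above a Shilov point with field $F$. Let $\rho:\Gal_F\to G$ be the monodromy, and suppose that $G\subset\GL_r(\Z_p)$. If $M\in\GL_r(\FF)$ and commuting matrices $\Theta_i\in M_r(F)$ satisfy
\begin{equation}\label{senmatrix}
M^{-1}\rho(\sigma)\sigma(M)=\exp\Big(\sum_i\gamma_i(\sigma)\Theta_i\Big)\qquad(\sigma\in\Gal_F),
\end{equation}
then $\theta(\lambda)=\sum_i\lambda(M\Theta_iM^{-1})\dlog t_i$ at $y$. Indeed, in a toric chart $\theta$ is defined by differentiating the action of $\Delta$ on a basis of locally analytic vectors, and the columns of $M$ form such a basis at $y$. We fix the sign of $\theta$ by this formula.

Let $F_n\subset\FF$ be the completed residue field of $Y_\infty/G_n$ at $y$. In congruences we tacitly extend scalars to $\OO_\FF$.

\begin{lem}\label{senkummer}
There is an integer $b$, depending only on $G$ and $(G_n)$, with the following property. Let $s\geq 1$, $n\geq s+b$ and $\lambda\in\Lambda^\vee$, and let $u\in\OO_{F_n}^\times$ satisfy $\kappa(u)\equiv\chi_\lambda\circ\rho\bmod p^s$. Then
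\[
\dlog u\equiv p^{-n}\theta(\lambda)\mod p^s\Omega^+_{F_n}.
\]
\end{lem}

Such a $u$ exists by Kummer theory. In particular $p^{-n}\theta(\lambda)\in\Omega^+_{F_n}\otimes\OO_\FF$.

\begin{proof}
By Ado's theorem we may assume that $G_n\subset1+p^{m}M_r(\Z_p)$, where $n-m$ is constant and $m\geq5$. We work over $F_n$, with coordinates chosen for $F_n$, and solve \eqref{senmatrix} by the usual successive approximation, cf.\ \cite{Fal}.

Almost purity gives $M\equiv1\bmod p^{m-1}$ such that $U_\sigma=M^{-1}\rho(\sigma)\sigma(M)$ is a cocycle of $\Delta$. It is congruent to $1$ modulo $p^{m-1}$. Suppose that its $Q$-component $U'$ is divisible by $p^l$, where $l\geq m-1$. Then $U'$ is an additive cocycle modulo $p^{l+m-1}$. Hence $U'_\sigma\equiv B-\sigma B\bmod p^{l+m-2}$ for some $B\in p^{l-1}M_r(Q)$. Replacing $M$ by $M(1+B)$ changes $U_\sigma$ by $\sigma B-B$ modulo $p^{l+m-3}$, and so increases $l$. In the limit we get \eqref{senmatrix} with $M-1$ and all $\Theta_i$ divisible by $p^{m-2}$. Modulo $p^{2m-5}$ it follows that
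\[
\log\rho(\sigma)\equiv M-\sigma M+\sum_i\gamma_i(\sigma)\Theta_i,\qquad M\Theta_iM^{-1}\equiv\Theta_i .
\]
Extend $\lambda$ to $M_r(\Q_p)$ by a fixed projection onto $\g$. Put $w=p^{-n}\lambda(M-1)$ and $a_i=p^{-n}\lambda(\Theta_i)\in F_n$. If $b$ is large, then $p^{-n}\theta(\lambda)\equiv\sum a_i\dlog t_i\bmod p^s$, and the cocycle
\[
\sigma\longmapsto\kappa(u)(\sigma)-\sum_i a_i\gamma_i(\sigma)+\sigma w-w
\]
takes values in $p^s\OO_\FF$. Its image under $\HT$ is $\dlog u-\sum a_i\dlog t_i$, which lies in $p^s\Omega^+_{F_n}$ by \eqref{integrality}.
\end{proof}

Fix an integer $N\geq\max(3,d)$ with $hp^{2-N}\leq 1/(32dp)$. We call a basis $\lambda_1,\dots,\lambda_h$ of $\Lambda^\vee$ \emph{adapted} at $y$ if $\theta(\lambda_1),\dots,\theta(\lambda_d)$ are linearly independent at $y$, and $\theta(\lambda_j)\in p^N\sum_{i\leq d}\OO_\FF\,\theta(\lambda_i)$ for $j>d$. In that case, let $e_n$ be the valuation of $p^{-nd}\theta(\lambda_1)\wedge\dots\wedge\theta(\lambda_d)$ with respect to the lattice $\bigwedge^d\Omega_{F_n}^+$.

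\begin{prop}\label{estimate}
\begin{enumerate}
\item Suppose that $\Lambda^\vee$ has an adapted basis, and let $n_0\geq N+b$. Then $0\leq e_n\leq1/(8p)$ for all $n\geq n_1$, where $n_1$ depends on $y$ only through an upper bound for $e_{n_0}$.
\item Suppose that $\theta$ is surjective at $y$. For any standard sequence, $\delta(F_n/F)-nd$ is bounded above, uniformly in $n$ and in the choice of $y$ above the given Shilov point.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $n\geq n_0$, and choose $u_1,\dots,u_h$ for $\lambda_1,\dots,\lambda_h$ as in Lemma \ref{senkummer}, with $s=N$. Then $F_{n+1}=F_n(u_1^{1/p},\dots,u_h^{1/p})$. The lemma shows that $e_n\geq0$, that $\dlog u_1\wedge\dots\wedge\dlog u_d$ is divisible by $p^{\min(e_n,d)}$, and that $\dlog u_j$ is divisible by $p^N$ for $j>d$. By Lemma \ref{kummer} (3) and (4),
\[
e_{n+1}=e_n-d+\delta(F_{n+1}/F_n)\leq e_n-\tfrac12\min(1,e_n/d)+\tfrac1{32dp}.
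\]
The right side is an increasing function of $e_n$ whose iterates converge to $1/(16p)$.

(2) Choose $\lambda_1,\dots,\lambda_d\in\g^\vee$ with independent images at $y$. Complete them to a basis, and multiply the remaining vectors by a large power of $p$. The resulting basis is adapted. For the dual lattice, the equality $e_{n+1}=e_n-d+\delta(F_{n+1}/F_n)$ and (1) give the bound. By shifting the index we get it for every standard sequence. For a standard sequence of normal subgroups, $F_n$ does not depend on $y$ up to $F$-isomorphism, which gives the uniformity.
\end{proof}

\section{Construction of $p$-th roots}\label{sec2}

For a function $f$ we write $v(f)$ for the infimum of its valuations at the rank one points, and $f\equiv g\bmod p^r$ means $v(f-g)\geq r$. For an ideal $J$ of a reduced affinoid algebra we put $J^+=\{f\in J: v(f)\geq0\}$.

\begin{definition}\label{roots}
Let $(A_n)$ be a sequence of reduced affinoid algebras with isometric transition maps, and let $J_n\subset A_n$ be ideals with $J_n\subset J_{n+1}$. We say that $(J_n)$ \emph{has roots} if there are an integer $c$ and a rational number $0<\tau\leq1$ such that, for every $n$ and $f\in J_n^+$, there are elements $f_i\in J^+_{n+i+c}$, $i\geq0$, with
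\[
f_0=f,\qquad f_{i+1}^p\equiv f_i\bmod p^\tau .
\]
\end{definition}

It suffices to check this for large $n$. For a tower indexed by a standard sequence, the property does not depend on the lattice.

\begin{lem}\label{upgrade}
If $(A_n)$ has roots, there is an integer $c$ such that, for all $n$ and $k$, every element of $A_n^+$ is a $p^k$-th power in $A^+_{n+k+c}/p$.
\end{lem}

\begin{proof}
The assertion holds with $p^\tau$ in place of $p$. We show that $\tau$ can be replaced by $\min(1,2\tau)$ at the cost of enlarging $c$. Let $k\geq1$ and $f\in A_n^+$. Write $f=g^p+p^\tau f'$ with $g,f'\in A^+_{n+1+c}$. There are $a,a'\in A^+_{n+k+1+2c}$ with $g\equiv a^{p^{k-1}}$ and $f'\equiv a'^{\,p^k}$ modulo $p^\tau$. Then $f\equiv(a+p^{\tau/p^k}a')^{p^k}\bmod p^{\min(1,2\tau)}$.
\end{proof}

\subsection*{Sen towers}

We use log adic spaces as in \cite{DLLZ}.

\begin{definition}
Let $V$ be a quasi-compact separated fs log smooth rigid space over $C$, of pure dimension $d\geq1$. Let $D$ be the locus where its log structure is nontrivial. Let $V_\infty\to V$ be a pro-Kummer-\'etale $G$-torsor whose Sen map over $V\setminus D$ extends to a surjection
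\[
\theta:\g^\vee\otimes\widehat\OO\longrightarrow\Omega_V^1(\log)\otimes\widehat\OO
\]
over $V_\infty$. A \emph{Sen tower} consists of such a torsor, a proper surjection $\pi:V\to U$ onto a normal affinoid, a Zariski closed subset $Z\subset U$, and a line bundle $\omega$ on $U$ with $\pi^*\omega=\Omega^d_V(\log)$, of one of the following two types:
\begin{itemize}
\item[(T)] $\pi$ is the identity and $Z=\emptyset$;
\item[(M)] $\pi^{-1}(Z)=D$, and $\pi$ is an isomorphism over $U\setminus Z$.
\end{itemize}
\end{definition}

We fix a Sen tower and a standard sequence with lattice $\Lambda$. Put $V_n=V_\infty/G_n$, $A_n=\OO(V_n)$ and $U_n=\Spa(A_n,A_n^+)$. The affinoid $U_n$ is normal and finite over $U$. Let $Z_n\subset U_n$ be the preimage of $Z$, let $j$ be the inclusion of its complement, and let $J_n\subset A_n$ be its radical ideal. Thus $J_n=A_n$ in type (T). We write $U_\infty$ and $Z_\infty$ for the limits, and put
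\[
P^+=\varprojlim_s\varinjlim_nH^0(U_{n,\et},\OO^+/p^s),\qquad P=P^+[1/p].
\]
This is a Banach algebra of functions on $U_\infty$, and $v(x)>0$ implies $x\in P^+$. Let $I\subset P$ be the ideal of functions vanishing on $Z_\infty$, and let $\overline J\subset I$ be the closure of $\bigcup J_n$.

We have $P=H^0(V_\infty,\widehat\OO)$. Indeed, $\OO^+/p^s$ has the same sections on the \'etale and Kummer \'etale sites of $V_n$. Moreover, $\pi_n:V_n\to U_n$ is proper with geometrically connected fibers, so $\OO^+/p^s\to\pi_{n*}\OO^+/p^s$ is an almost isomorphism by the relative primitive comparison theorem \cite[\S3]{SchS}, \cite[Ch.~7]{Zav}. Consequently every $\xi\in\bigwedge^d\g^\vee$ gives a section
\[
\theta_\xi=(\textstyle\bigwedge^d\theta)(\xi)\in P\otimes\omega ,
\]
and these sections have no common zero on $U_\infty$. Here $\otimes\,\omega$ stands for $\otimes_{\OO(U)}\,\omega(U)$. We measure sections of $\omega$ by embedding $\omega(U)$ as a direct summand of a free module.

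\begin{lem}\label{max}
For $x\in P$, the valuation $v(x)$ is the infimum of the valuations of $x$ at the points of $U_\infty$ above the Shilov points of $U$.
\end{lem}

\begin{proof}
Choose a compatible system of connected components $U_n^0\subset U_n$, and let $R$ be an absolute integral closure of the domain $\varinjlim\OO^+(U_n^0)$. Its $p$-adic completion $\widehat R$ is perfectoid, and every rank one point of $\varprojlim U_n^0$ lifts to $\widehat R[1/p]$. The pullback of $x$ is an element of $\widehat R[1/p]$. It is therefore a uniform limit of functions on irreducible finite covers of $U^0_0$, and the assertion holds for such functions.
\end{proof}

\subsection*{Approximation by differential forms}

We use the following form of Artin vanishing. It is proved by Zavyalov \cite[Ch.~7]{Zav}, using the perfectoidization of Bhatt--Scholze \cite{BS}.

\begin{theo}[Zavyalov]\label{artin}
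Let $Y$ be a $C$-affinoid of dimension $\leq k$, and $\mathcal G$ a Zariski-constructible sheaf of $\mathbb F_p$-modules on $Y$. Then $H^i(Y_{\et},\mathcal G\otimes\OO^+/p)$ is almost zero for $i>k$.
\end{theo}

\begin{prop}\label{key}
Let $s>\epsilon>0$ be rational numbers, $n\geq s+b+1$, $\xi\in\bigwedge^d\Lambda^\vee$ and $x\in H^0(U_{n,\et},j_!\OO^+/p^s)$. There is $\beta\in J_n\otimes\omega$ with the following property. Let $y$ be a geometric point of $U_\infty$ above a Shilov point, and suppose that the stalk of $x$ at $y$ is represented by some $x_y\in\OO_{F_n}$. Then
\[
\beta\equiv p^{-nd}x_y\theta_\xi\mod p^{s-\epsilon}\textstyle\bigwedge^d\Omega^+_{F_n}\quad\text{at }y.
\]
\end{prop}

\begin{proof}
Let $\mathcal C_s=R\Gamma(U_{n,\mathrm{ket}},\OO^+/p^s)$ in type (T), and $\mathcal C_s=R\Gamma(U_{n,\et},j_!\OO^+/p^s)$ in type (M). Put $\mathcal C=R\varprojlim_s\mathcal C_s$.

We first show that $H^i(\mathcal C_1)$ is almost zero for $i>d$. In type (M) this is Theorem \ref{artin}. In type (T), let $\overline{\mathcal M}$ be the characteristic monoid of $U_n$. The $q$-th direct image of $\OO^+/p$ from the Kummer \'etale site to the \'etale site is $\bigwedge^q(\overline{\mathcal M}^{\rm gp}/p)\otimes\OO^+/p$, by the computation of stalks in \cite[\S4.4]{DLLZ}. The first factor is Zariski-constructible and supported in dimension $\leq d-q$. So Theorem \ref{artin} and the Leray spectral sequence apply. It follows that $\mathcal C$ is almost concentrated in degrees $\leq d$, and that $H^d(\mathcal C)\to H^d(\mathcal C_s)$ is almost surjective.

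A class $\alpha\in H^d(\mathcal C)$ has a Hodge--Tate form $\HT(\alpha)$ on the smooth space $V_n\setminus D_n$, where $D_n$ is the preimage of $D$. We claim that this form extends to an element of $J_n\otimes\omega$.

In type (T), work \'etale locally, on an affinoid $Y$ with a toric chart. Let $T_1,\dots,T_d$ be a basis of the group of the chart. Then $H^d(Y_{\mathrm{proket}},\widehat\OO)$ is the free $\OO(Y)$-module on $\kappa(T_1)\cup\dots\cup\kappa(T_d)$, by the toric computation of \cite[\S6.1]{DLLZ}. The form of this class is $\dlog T_1\wedge\dots\wedge\dlog T_d$, which proves the claim.

In type (M), choose locally on $V_n$ a toric resolution $Y\to V_n$, with boundary $D_Y$. The class $\alpha$ pulls back to the ordinary pro-\'etale cohomology of $\widehat\OO$ on $Y$. Hence its form is a section of $\Omega_Y^d=\Omega^d_Y(\log)(-D_Y)$. Since $\Omega^d_Y(\log)$ is the pullback of $\omega$ and $V_n$ is normal, $\HT(\alpha)$ is a section of $\omega$ on $V_n$ which vanishes on $D_n$. This proves the claim.

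By linearity we may assume that $\xi=\lambda_1\wedge\dots\wedge\lambda_d$ with $\lambda_i\in\Lambda^\vee$. The characters $\chi_{\lambda_i}$ modulo $p^{\lceil s\rceil}$ define Kummer \'etale classes on $V_n$, and \'etale classes on $V_n\setminus D_n$. In both types we can therefore form
\[
p^\epsilon x\cup\chi_{\lambda_1}\cup\dots\cup\chi_{\lambda_d}\in H^d(\mathcal C_s).
\]
Lift this class to $\alpha\in H^d(\mathcal C)$, and put $\beta=p^{-\epsilon}\HT(\alpha)$.

At $y$, choose units $u_i$ for the $\lambda_i$ as in Lemma \ref{senkummer}. The restriction of $\alpha$ and the class $p^\epsilon x_y\,\kappa(u_1)\cup\dots\cup\kappa(u_d)$ have the same image in $H^d(\Gal_{F_n},\OO_\FF/p^s)$. Their difference thus lies in $p^sH^d(\Gal_{F_n},\OO_\FF)$. By \eqref{integrality} we get $\beta\equiv x_y\,\dlog u_1\wedge\dots\wedge\dlog u_d$ modulo $p^{s-\epsilon}\bigwedge^d\Omega^+_{F_n}$, and Lemma \ref{senkummer} finishes the proof.
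\end{proof}

We say that the Sen tower is \emph{dense} if $\bigcup A_n$ is dense in $P$. In that case the Berkovich spectrum of $P$ is the limit of those of the $A_n$, so the $\theta_\xi$ generate $P\otimes\omega$.

\begin{cor}\label{approx}
\begin{enumerate}
\item We have $I\theta_\xi\subset\overline J\otimes\omega$ for all $\xi$. In particular, $I=\overline J$ if the tower is dense.
\item Every Sen tower of type {\rm(T)} is dense.
\item If the tower is dense, there are integers $s$ and $n_0$ with the following property. For $n\geq n_0$ and $f\in A_n^+$ with $v(f|_{Z_n})\geq s$, there is $g\in J_n$ with $f\equiv g\bmod p$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\epsilon=1$ in Proposition \ref{key}. By Proposition \ref{estimate} (2), there is a constant $c_1$, independent of $n$, $s$, $x$ and $y$, such that
\begin{equation}\label{error}
p^{nd}\beta-x_y\theta_\xi\ \text{ has valuation }\geq s-c_1\text{ at }y .
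\end{equation}

(1) Let $x\in I\cap P^+$ and $\xi\in\bigwedge^d\Lambda^\vee$. For large $n$, the reduction of $x$ modulo $p^{s+2}$ is a section of $j_!\OO^+/p^{s+2}$ on $U_n$. Its value at $y$ is then $\Gal_{F_n}$-invariant modulo $p^{s+2}$. By Ax's theorem \cite{Ax}, whose constant is $p/(p-1)^2\leq2$, this value is congruent modulo $p^s$ to an element of $\OO_{F_n}$. So \eqref{error} applies at all points above the Shilov points. Lemma \ref{max} shows that $p^{nd}\beta$ tends to $x\theta_\xi$ as $s\to\infty$.

(2) Here $I=P$, and $\overline J$ is the completion of $\bigcup A_n$. By (1) with $x=1$, the $\theta_\xi$ lie in $\overline J\otimes\omega$. They have no common zero on the Berkovich spectrum of $\overline J$. Hence $\sum\mu_\xi\theta_\xi=1$ for some $\mu_\xi\in\overline J\otimes\omega^{-1}$, where $\xi$ runs through a basis. For every $x\in P$ we get $x=\sum\mu_\xi(x\theta_\xi)\in\overline J$.

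(3) By density, $\sum\mu_\xi\theta_\xi\equiv1\bmod p$ for some sections $\mu_\xi$ of $\omega^{-1}$ of finite level. Apply Proposition \ref{key} to $f$ modulo $p^s$ and to each $\xi$ in a basis of $\bigwedge^d\Lambda^\vee$, and put $g=p^{nd}\sum\mu_\xi\beta_\xi$. If $s$ is large in terms of $c_1$ and the $\mu_\xi$, then \eqref{error} gives $g\equiv f\bmod p$ at the Shilov points of $U_n$, and hence everywhere.
\end{proof}

\subsection*{The main construction}

\begin{theo}\label{mainroots}
For a dense Sen tower, the sequence $(J_n)$ has roots.
\end{theo}

We begin with the case where a single decomposable $\theta_\xi$ vanishes nowhere. Density is not assumed in the following lemma.

\begin{lem}\label{bigcell}
Suppose that there are $\xi=\lambda_1\wedge\dots\wedge\lambda_d$ with $\lambda_i\in\g^\vee$, and a generator $\omega_0$ of $\omega$ on some $U_n$, such that $\theta_\xi/\omega_0\equiv1\bmod p$. Then $(J_n)$ has roots.
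\end{lem}

\begin{proof}
Complete the $\lambda_i$ to a basis of $\g^\vee$. The coordinates of $\theta(\lambda_j)$, $j>d$, in the basis $\theta(\lambda_1),\dots,\theta(\lambda_d)$ are bounded on $V_\infty$. After multiplying these $\lambda_j$ by a power of $p$, the basis is adapted at every point. We take the dual lattice as $\Lambda$. At a fixed large level $n_0$, the number $e_{n_0}$ is the valuation of $p^{-n_0d}\omega_0$ at one of finitely many Shilov points. By Proposition \ref{estimate} (1), for large $n$ we have $e_{n-1},e_n\leq1/(8p)$ at all points $y$ above the Shilov points.

Let $f\in J_{n-1}^+$. At such a point, Cramer's rule and Lemma \ref{senkummer} give
\[
df\in\Omega^+_{F_{n-1}}\subset p^{-e_{n-1}}\sum_{i\leq d}\OO_\FF\,p^{1-n}\theta(\lambda_i)\subset p^{3/4}\Omega^+_{F_n}\otimes\OO_\FF .
\]
By Lemma \ref{kummer} (1), $f\equiv x_y^p\bmod p^{3/4}$ for some $x_y\in\OO_{F_n}$.

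Put $s=3/(4p)$. On $U_{n,\et}$ the Frobenius $j_!\OO^+/p^s\to j_!\OO^+/p^{3/4}$ is an isomorphism, as one checks on stalks. Let $x$ be the global section with $x^p=f$. Its stalk at $y$ is represented by $x_y$. Take $\beta$ from Proposition \ref{key} with $\epsilon=1/(8p)$, and put $g=p^{nd}\beta/\omega_0\in J_n$. Since $s-\epsilon-e_n\geq1/(2p)$, we have $g\equiv x_y\bmod p^{1/(2p)}$ at $y$. Thus $v(g)\geq0$ and $g^p\equiv f\bmod p^{1/2}$ at every Shilov point of $U_n$, and hence on $U_n$. Iterating gives the sequence required in Definition \ref{roots}.
\end{proof}

We reduce to this case by a variant of Jouanolou's device: we add variables which fill up the kernel of $\theta$.

\begin{proof}[Proof of Theorem \ref{mainroots}]
The $\theta_\xi$ generate $P\otimes\omega$ and satisfy the Pl\"ucker relations. They therefore define a direct summand of $\g^\vee\otimes P$ whose fiber at every point of $V_\infty$ is $\ker\theta$. Choose a projector onto it. By density and Newton's method, this projector is a limit of projectors of finite level. Let $q$ be a sufficiently close projector, defined over $A_n$, and let $E\subset\g^\vee\otimes A_n$ be its image. Then $q$ maps $\ker\theta$ isomorphically onto $E$ at every point. In other words,
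\begin{equation}\label{complement}
(\theta,q):\g^\vee\otimes\widehat\OO\longrightarrow(\Omega^1_{V_n}(\log)\oplus E)\otimes\widehat\OO
\end{equation}
is an isomorphism over $V_\infty$.

Let $\lambda_1,\dots,\lambda_h$ be a basis of $\g^\vee$. We view $z_a=q(\lambda_a)$ as a function on the vector bundle $(\Spec\Sym E)^{\rm an}$ over $U_n$. For $m\geq1$, let $W$ be the affinoid defined in this bundle by $|z_a|\leq|p^m|$ for all $a$. Put $V'=V_n\times_{U_n}W$, with the log structure pulled back from $V_n$. It is log smooth of dimension $h$, and $\Omega^h_{V'}(\log)$ is the pullback of $\omega\otimes\det E$.

Over $V'$, consider the product of the pullback of $V_\infty$ with the $p$-power Kummer towers of the units $1+z_a$. This is a torsor under $G_n\times\Z_p^h$. By functoriality its Sen map is
\[
\theta'(\lambda,\mu)=\theta(\lambda)+\sum_a\mu_a\,\dlog(1+z_a),\qquad\lambda\in\g^\vee,\ \mu\in\Q_p^h,
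\]
and this formula extends over the boundary. Let $\lambda'_a=(\lambda_a,\mathbf e_a)$, where $(\mathbf e_a)$ is the standard basis of $\Q_p^h$, and let $\xi'=\lambda_1'\wedge\dots\wedge\lambda'_h$. Along the zero section we have $\Omega^1_{V'}(\log)=\Omega^1_{V_n}(\log)\oplus E$ and $\theta'(\lambda'_a)=(\theta,q)(\lambda_a)$. By \eqref{complement}, the restriction of $\theta'_{\xi'}$ to the zero section generates $P\otimes\omega\otimes\det E$.

By density there is a generator $\omega_0$ of $\omega\otimes\det E$, of finite level, such that $\theta'_{\xi'}/\omega_0\equiv1\bmod p^2$ along the zero section. The locus $|\theta'_{\xi'}/\omega_0-1|\leq|p|$ is open, and the intersection over $m$ of the spaces $V_\infty\times_{U_n}W$ is the zero section. By quasi-compactness, $\theta'_{\xi'}/\omega_0\equiv 1\bmod p$ everywhere once $m$ is large.

For such an $m$, the map $V'\to W$ carries a Sen tower of the same type, to which Lemma \ref{bigcell} applies. At the level $G_k\times p^k\Z_p^h$ its affinoid is
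\[
W_k=(U_k\times_{U_n}W)\big[(1+z_1)^{1/p^k},\dots,(1+z_h)^{1/p^k}\big].
\]
The maps $W_k\to U_k$ have compatible sections, given by $z_a=0$ and $(1+z_a)^{1/p^k}=1$. Given $f\in J_k^+$, we pull it back to $W_k$, take the sequence provided by Lemma \ref{bigcell}, and restrict it along these sections.
\end{proof}

\begin{cor}\label{typeT}
For a Sen tower of type {\rm(T)}, the sequence $(A_n)$ has roots, and $P$ is the perfectoid algebra $(\varinjlim A_n^+)^\wedge[1/p]$.
\end{cor}

\begin{proof}
Combine Corollary \ref{approx} (2), Theorem \ref{mainroots} and Lemma \ref{upgrade}.
\end{proof}

\begin{remark}
Rodr\'iguez Camargo conjectured that a $p$-adic Lie tower is perfectoid exactly when its Sen map is surjective \cite[Conj.~3.3.5]{RC2}. Corollary \ref{typeT} is a quantitative form, valid over every affinoid, of one implication. The other implication is false, by Qiu--Yu \cite{QY}.
\end{remark}

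\section{An almost vanishing theorem on perfectoid spaces}\label{sec3}

Cohomology in this section is taken on the analytic site. Let $Y$ be affinoid perfectoid over $C$, and let $Z\subset Y$ be Zariski closed, with complement $j$. By \cite[Thm.~7.4, Rem.~7.5]{BS}, $Z$ is affinoid perfectoid and $\OO^+(Y)\to\OO^+(Z)$ is almost surjective. Let $I^+(Y)$ be the kernel. The almost acyclicity theorem \cite{Sch12} then gives an almost isomorphism
\begin{equation}\label{zariski}
R\Gamma(Y,j_!\OO^+/p^s)\simeq I^+(Y)/p^s .
\end{equation}

\begin{prop}\label{vanishing}
Let $Y$ be a quasi-compact quasi-separated perfectoid space over $C$, and let $\LL$ be an invertible $\OO_Y^+$-module generated by global sections $f_0,\dots,f_r$. Suppose that the open subspaces
\[
Y_i=\{|pf_l|\leq|f_i|\text{ for all }l\}
\]
are affinoid perfectoid. Let $Z\subset Y$ be a closed subset, possibly empty, which is Zariski closed in each $Y_i$, and let $j$ be the inclusion of its complement. Let $\mathcal M$ be an invertible $\OO^+$-module on $Y\setminus Z$ with $\mathcal M^{p^k}\cong j^*\LL$ for some $k\geq0$. Then $H^q(Y,j_!\mathcal M/p)$ is almost zero for $q>0$.
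\end{prop}

\begin{proof}
We work with almost modules. Put $\mathcal F(a)=j_!j^*\LL^a/p$.

\emph{Step 1: for $a\geq0$, the sheaf $\mathcal F(a)$ is acyclic on every rational subset $Y'\subset Y_i$.} On $Y'$ we have $\LL\cong\sum_lg_l\OO^+$, where $g_l=f_l/f_i$, so that $g_i=1$. By the approximation lemma \cite[Cor.~6.7]{Sch12}, we can replace the $g_l$ by functions with compatible $p$-power roots without changing $\max(1,|g_l|)$, and hence without changing this sheaf. Cover $Y'$ by the rational subsets on which a given $|g_l|$ is maximal. Their preimages cover the affinoid perfectoid space
\[
H=\{|g_lT|\leq1\text{ for all }l\}\subset Y'\times\Spa C\langle T^{1/p^\infty}\rangle .
\]
Over a rational subset $Y''$ on which $|g_l|$ is maximal, $H$ is the perfectoid unit disc with coordinate $g_lT$. The ideal of the preimage of $Z$ in this disc, taken modulo $p$, is
\[
\bigoplus_{a\in\Z[1/p]_{\geq0}}\big(I^+(Y'')/p\big)\,g_l^aT^a .
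\]
For an integer $a$, the summand of degree $a$ is $\mathcal F(a)(Y'')$. So the \v Cech complex which computes $R\Gamma(Y',\mathcal F(a))$ is a direct summand of the one which computes $R\Gamma(H,j_!\OO^+/p)$. The latter is acyclic in positive degrees by \eqref{zariski}.

\emph{Step 2: for $q>0$ and $a\geq0$, the map $f_i:H^q(Y,\mathcal F(a))\to H^q(Y,\mathcal F(a+1))$ is zero.} By Step 1, every class comes from cohomology with supports in $Y\setminus Y_i$. On an open neighborhood of this closed set we have $f_i\in p\LL$.

\emph{Step 3: $H^q(Y,\mathcal F(a))=0$ for $q>0$ and large $a$.} For $q>r$ this follows from Step 1, using the cover by the $Y_i$. Suppose that it is known in degrees $>q$. The Koszul complex of $f_0,\dots,f_r$ is locally split exact. It shows that $H^q(Y,\mathcal F(a-1))^{r+1}\to H^q(Y,\mathcal F(a))$ is surjective for large $a$. This map is zero by Step 2.

\emph{Step 4.} We use Frobenius as in the proof of the vanishing in weight one in \cite{RC1}. For $m\geq k$, the $p^m$-th power map is a semilinear isomorphism $j_!\mathcal M/p^{1/p^m}\cong\mathcal F(p^{m-k})$. For large $m$ the right side has no higher cohomology by Step 3. Finally, $j_!\mathcal M/p$ is a successive extension of copies of $j_!\mathcal M/p^{1/p^m}$.
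\end{proof}

\section{The perfectoid integral models}\label{sec4}

\subsection*{Arithmetic towers and the toroidal compactification}

We work in a class of towers which is stable under passage to the boundary strata.

\begin{definition}
Let $\mathbf H$ be an adjoint $\Q$-group, with no $\Q$-simple factor of compact type, whose symmetric space $\mathcal D$ is Hermitian. Let $\Gamma\subset\mathbf H(\Q)^+$ be a neat arithmetic subgroup, and let $S=\Gamma\backslash\mathcal D$. Suppose that the inclusion of $\Gamma$ in $\mathbf H(\Q_p)$ factors as
\[
\Gamma\xrightarrow{\ \rho\ }G\longrightarrow\mathbf H(\Q_p),
\]
where $G$ is a compact $p$-adic Lie group and the second map is continuous. Let $(G_n)$ be a standard sequence of normal subgroups. The finite \'etale covers $S_n\to S$ attached to the $\Gamma$-sets $G/G_n$ form an \emph{arithmetic tower}.
\end{definition}

Over each connected component of $\Sh_{K,C}$, the varieties $\Sh_{K^pK_p(n),C}$ form an arithmetic tower. Here $\mathbf H=\mathbf G^{\rm ad}$, and $G$ is the quotient of $K_p$ by a closed central subgroup. We allow $S$ to be a point, in which case all the statements below are trivial.

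\begin{lem}\label{surjective}
Let $S^{\tor}$ be a smooth toroidal compactification of $S$ with strict normal crossings boundary. Its normalizations in the $S_n$ form a pro-Kummer-\'etale $G$-torsor with surjective Sen map.
\end{lem}

\begin{proof}
The normalizations are Kummer \'etale by Abhyankar's lemma. Complete $(\mathbf H,\mathcal D)$ to a Shimura datum, and choose a neat level $K'$ for it. The Sen map of the corresponding tower of toroidal compactifications is surjective by \cite[Thm.~1.1.4]{RC3}. Put $\Gamma'=\Gamma\cap K'$. For a sufficiently fine smooth cone decomposition, $(\Gamma'\backslash\mathcal D)^{\tor}$ has log \'etale maps onto $S^{\tor}$ and to $\Sh_{K'}^{\tor}$. Log \'etale maps preserve $\Omega^1(\log)$, and surjectivity can be checked at points. By compatibility with pullback and pushout, the Sen map of the torsor on $S^{\tor}$ defined by $\Gamma\to\mathbf H(\Q_p)$ is surjective. This map factors through the Sen map of the $G$-torsor.
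\end{proof}

Thus every affinoid open of $S^{\tor}$ carries a Sen tower of type (T), and Corollary \ref{typeT} applies to it. In particular, the tower over $S^{\tor}$ has a perfectoid tilde limit, in which the preimage of every affinoid open is affinoid perfectoid; see \cite[\S2.4]{SW} for the formation and uniqueness of such limits.

\subsection*{The minimal compactification}

We need three facts about the minimal compactification $S^*$.

\medskip
(a) One can choose $S^{\tor}$ smooth, with strict normal crossings boundary $D$, such that $\pi:S^{\tor}\to S^*$ is the normalized blow-up of an ideal $\mathfrak a$ whose zero locus is the boundary \cite[Ch.~IV, \S2]{AMRT}. Moreover, $\Omega^d_{S^{\tor}}(\log)$ is the pullback of a line bundle $\omega$ on $S^*$ \cite[Prop.~3.4]{Mum}. So every affinoid open $U\subset S^*$ carries a Sen tower of type (M), with $V=\pi^{-1}(U)$.

\medskip
(b) A stratum $T\subset S^*$ has the form $\Gamma_T\backslash\mathcal D_T$. Here $\Gamma_T$ is the image of $\Gamma\cap\mathbf P(\Q)$ in the adjoint Hermitian quotient $\mathbf H_T$ of a rational parabolic subgroup $\mathbf P$. The normalization of the closure of $T$ is $T^*$, and the boundary of $T^*$ maps to strata of smaller dimension \cite{BB}.

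Let $Q\subset G$ be the closure of $\rho(\Gamma\cap\mathbf P(\Q))$, and let $Q'\subset Q$ be the closure of the image of $\ker(\Gamma\cap\mathbf P(\Q)\to\Gamma_T)$. Then $\Gamma_T\to Q/Q'\to\mathbf H_T(\Q_p)$ defines an arithmetic tower $(T_n^0)$. The reduced preimage $T_n\subset S_n^*$ of $T$ is the disjoint union of the $G$-translates of $T_n^0$. The approximation and root statements which we use on strata can be checked one component at a time. They therefore pass from $(T_n^0)$ to $(T_n)$, with the same constants.

\medskip
(c) Let $Z_n^k\subset S_n^*$ be the reduced union of the strata of dimension $\leq k$, with $Z_n^{-1}=\emptyset$. Then the ideal of $Z_n^{k-1}$ in $Z_n^k$ is the direct image of the ideal of the boundary in $\coprod_{\dim T=k}T_n^*$.

To see this, apply (a) to the components of $S_n$. It shows that the pair $(S_n^*,\pi_*D)$ is log canonical, with crepant resolution $\pi$. The closure of each boundary stratum is the image of a closed stratum of $D$, so it is a log canonical center. By a theorem of Ambro and Fujino \cite[Thm.~9.1]{Fuj}, every union of log canonical centers is seminormal. Hence $Z_n^k$ is seminormal. Now take a local section of the ideal of the boundary in $\coprod T_n^*$, and extend it by zero on $Z_n^{k-1}$. It is constant on the fibers of the finite surjection $Z_n^{k-1}\sqcup\coprod T^*_n\to Z_n^k$, so it descends to $Z_n^k$.

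\begin{prop}\label{densemin}
For every arithmetic tower and every affinoid open $U\subset S^*$, the Sen tower in {\rm(a)} is dense.
\end{prop}

\begin{proof}
We first prove the following assertion.
\begin{equation}\tag{$*$}
\text{If $x\in P$ and $v(x|_{Z_\infty})\geq s+2$, then $x\equiv g\bmod p^s$ for some $g\in\textstyle\bigcup J_n$.}
\end{equation}
We already know that $V_\infty$ is a perfectoid space, with $\OO(V_\infty)=P$. Choose generators $f_0,\dots,f_r\in\OO^+(U)$ of $\mathfrak a(U)$. They define a finite map $V\to U\times\mathbb P^r$, and they generate an invertible $\OO^+$-module $\LL$ on $V_\infty$. The loci $\{|pf_l|\leq|f_i|\text{ for all }l\}$ in $V$ are affinoid, so Proposition \ref{vanishing} applies to $V_\infty$ and its boundary.

On the complement of the boundary put
\[
\mathcal M_k=\{x\in\OO:\ |x|^{p^k}\leq\max_l|f_l|\}.
\]
Locally, every unit has the same absolute value as a function with compatible $p$-power roots. So $\mathcal M_k$ is invertible and $\mathcal M_k^{p^k}\cong j^*\LL$. These sheaves increase with $k$, and their union lies between $\m\OO^+$ and $\OO^+$. Passing to the direct limit, we see that $H^q(V_\infty,j_!\OO^+/p)$ is almost zero for $q>0$.

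Consider the \v Cech complex of the ideals $I^+$ for a finite affinoid cover of $V$. Its terms are complete and torsion free. By \eqref{zariski}, it is almost exact modulo $p$ in positive degrees. By successive approximation it is itself almost exact in positive degrees. This has two consequences.

First, $I^+(V_\infty)\to H^0(V_\infty,j_!\OO^+/p^s)$ is almost surjective for all $s$. In $(*)$ we may rescale and assume that $x\in P^+$ and $s>0$. Then $px$ modulo $p^{s+1}$ lifts to $I^+(V_\infty)$, so $x$ is congruent modulo $p^s$ to an element of $I$.

Second, the ideal sheaf $\mathscr I\subset\OO_{V_\infty}$ of the boundary has no higher \v Cech cohomology. The same holds for $\mathscr I\otimes\omega^a$, $a\in\Z$, because $\omega$ comes from the affinoid $U$ and its powers are direct summands of free modules. The Koszul complex of the sections $\theta_\xi$ is split exact on the members of the cover. We tensor it with $\mathscr I$ and take global sections, and obtain $I\otimes\omega=\sum_\xi I\theta_\xi$. By Corollary \ref{approx} (1) this gives $I=\overline J$. Assertion $(*)$ follows.

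Now let $x\in P$. We show by induction on $k$ that, for every $s$, there is $a\in\bigcup A_n$ with $x\equiv a\bmod p^s$ on $Z^k_\infty\cap U_\infty$. Choose $a$ with $x\equiv a\bmod p^{s+2}$ on $Z_\infty^{k-1}\cap U_\infty$. For each stratum $T$ of dimension $k$, pull $x-a$ back to the tower over the affinoid $T^*\times_{S^*}U$. By (b) and $(*)$, this pullback is congruent modulo $p^s$ to a function of finite level which vanishes on the boundary. By (c), these functions define a function on $Z_n^k\cap U_n$ which vanishes on $Z_n^{k-1}$. We lift it to $A_n$ and add it to $a$. The case $k=\dim S$ is the proposition.
\end{proof}

It remains to glue the roots on the strata with a bounded loss in the level.

\begin{lem}\label{glue}
Let $(B_n)$ and $(B'_n)$ be sequences of reduced affinoid algebras with isometric transition maps. Let $B_n\to B'_n$ be compatible surjections with kernels $J_n$. Suppose that $(J_n)$ and $(B_n')$ have roots. Suppose also that there is $s$ such that, for large $n$, every element of $B_n'^+$ has a lift to $B_n$ of valuation $\geq-s$. Then $(B_n)$ has roots.
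\end{lem}

\begin{proof}
Choose $c$ and $\tau$ which work for both $(J_n)$ and $(B_n')$. Let $\mathrm E(r,m)$ be the following statement: for large $n$, every element of $B_n'^+$ has a lift to $B_{n+m}$ of valuation $\geq-r$. We claim that, for $r>0$,
\[
\mathrm E(r,m)\ \Longrightarrow\ \mathrm E\big(\max(r/p,\,r-\tau/p),\,m+c+1\big).
\]
Let $a\in B_n'^+$, and take lifts $f,f'\in B_{n+m}$ of $a$ and $a^p$ of valuation $\geq-r$. Then $f^p-f'\in p^{-pr}J^+_{n+m}$. So there is $g\in p^{-r}J^+_{n+m+c+1}$ with $g^p\equiv f^p-f'\bmod p^{\tau-pr}$. It follows that $(f-g)^p\equiv f'\bmod p^{\tau-pr}$, and $f-g$ is the required lift of $a$. Starting from $\mathrm E(s,0)$, we obtain $\mathrm E(\epsilon,m)$ for $\epsilon=\tau/(2p)$ and some $m$.

Let $f\in B_n^+$, with $n$ large. Choose $a_i\in B'^+_{n+i+c}$ as in Definition \ref{roots} for the image of $f$, and write $a_i-a_{i+1}^p=p^\tau r_i$. Lift $a_i$ and $r_i$ to $\tilde a_i$ and $\tilde r_i$ by $\mathrm E(\epsilon,m)$, taking $\tilde a_0=f$. Then
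\[
g_{i,0}=\tilde a_i-\tilde a_{i+1}^p-p^\tau\tilde r_i\in p^{-\tau/2}J^+_{n+i+c+m+1}.
\]
We apply Definition \ref{roots} to $p^{\tau/2}g_{i,0}$ and rescale. For $l\geq1$ this gives elements
\[
g_{i,l}\in p^{-\epsilon}J^+_{n+i+l+2c+m+1},\qquad g_{i,l}^p\equiv g_{i,l-1}\bmod p^{\tau/2}.
\]
Put $f_i=\tilde a_i+\sum_{l=1}^ig_{i-l,l}\in B_{n+i+2c+m+1}$. All the summands have valuation $\geq-\epsilon$, and $1-p\epsilon\geq\tau/2$. Therefore, modulo $p^{\tau/2}$,
\[
f_{i+1}^p\equiv\tilde a_{i+1}^p+g_{i,0}+\sum_{l=1}^ig_{i-l,l}\equiv f_i .
\]
Since $f_0=f$, this congruence also shows by induction that $v(f_i)\geq0$.
\end{proof}

\subsection*{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Cover $\X$ by finitely many affine opens, and let $U$ be the generic fiber of one of them. Over this open, $\X_n$ is the formal spectrum of $A_n^+$. We claim that $(A_n)$ has roots. We may treat the connected components of the Shimura variety separately. In the toroidal case the claim is Corollary \ref{typeT}, by Lemma \ref{surjective}.

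In the minimal case, put $B_n^k=\OO(Z_n^k\cap U_n)$, and let $J_n^k$ be the kernel of the surjection $B_n^k\to B_n^{k-1}$. By (c), $J_n^k$ is isometric to the ideal of the boundary in $\coprod_{\dim T=k}T_n^*\times_{S^*}U$. By (b), Proposition \ref{densemin} and Theorem \ref{mainroots}, the sequence $(J_n^k)$ has roots. In the same way, Corollary \ref{approx} (3) gives an integer $s\geq1$ with the following property for large $n$: every $f\in(B_n^k)^+$ whose image in $B_n^{k-1}$ has valuation $\geq s$ is congruent modulo $p$ to an element of $J_n^k$.

Suppose that $f\in B_n^k$ lifts an element of $(B_n^{k-1})^+$ and has valuation $-r<-s$. Applying this property to $p^rf$, we get another lift in $B_n^k$, of valuation $\geq1-r$. After finitely many steps we reach a lift of valuation $\geq-s$. So Lemma \ref{glue} applies, and by induction $(B_n^k)$ has roots for every $k$. This proves the claim.

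By Lemma \ref{upgrade}, the image of $A_n^+/p$ in $A^+_{n+k+c}/p$ is contained in the image of
\[
\varphi^k:A^+_{n+k+c}/p^{1/p^k}\longrightarrow A^+_{n+k+c}/p .
\]
This map is injective, because $v(f^p)=p\,v(f)$. Hence the factorization exists and is unique on each affine open, and the factorizations glue. Taking $k=1$ and passing to the limit shows that the completion of $\varinjlim A_n^+$ is perfectoid. The assertion about the generic fiber follows from \cite[Prop.~2.4.2]{SW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Over an affine open of $\X$, let $A$ be the direct limit of the affinoid algebras of the tower in question, and let $A^+$ be its subring of elements of valuation $\geq 0$. In both cases $A$ is an algebra over $\Q_p(\mu_{p^\infty})$. In the Hodge type case this structure comes from the Weil pairing. We have to show that Frobenius is surjective on $A^+/p$.

Let $f\in A^+$. By Theorem \ref{thm1} and the density of $\overline L$ in $C$, there are a finite Galois extension $L'/L$ and $g\in(A\otimes_LL')^+$ with $g^p\equiv f\bmod p$. Then $\sigma g\equiv g\bmod p^{1/p}$ for all $\sigma\in\Gal(L'/L)$. By Tate's theorem \cite[\S3.2]{Tat}, there is $a\in\Q_p(\mu_{p^\infty})\otimes_{\Q_p}L'$ with $\Tr_{L'/L}(a)=1$ and $v(a)\geq-1/(2p)$. The element $g_0=\Tr_{L'/L}(ag)\in A$ is congruent to $g$ modulo $p^{1/(2p)}$. So $g_0\in A^+$ and $f\equiv g_0^p\bmod p^{1/2}$.

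Choose $\varpi\in\Z_p[\mu_{p^\infty}]$ of valuation $1/p^2$. Then $f=g_0^p+\varpi^pf_1$ with $f_1\in A^+$. Repeating the argument with $f_1$, and so on, we get $f\equiv(\sum_{i<p}\varpi^ig_i)^p\bmod p$.
\end{proof}

\begin{remark}
The coefficient of $k$ in the level $n+k+c$ cannot be lowered in general. On the special fiber of the modular curve of level $p^m$, a local parameter at a cusp of level $p^n$ vanishes to order $p^{m-n}$. So it is not a $p^k$-th power if $m<n+k$.

On the other hand, Lurie's factorization for the Katz--Mazur models needs no shift and no extension of scalars to $\OO_C$. We do not determine the smallest possible $c$. Nor do we decide whether the roots of unity in Theorem \ref{thm2} can be omitted for every Shimura variety of positive dimension.
\end{remark}

\section{Cohomology of ample sheaves}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $Y$ be the generic fiber of $\X_\infty$. Let $j$ be the identity of $Y$ if $\mathcal F=\LL$, and the inclusion of the complement of the boundary if $\mathcal F=\LL\otimes\mathcal I$. Choose a finite affine cover of $\X$ which trivializes $\LL$, and let $N$ be the \v Cech complex of $\mathcal F$ for its preimage in $\X_\infty$. The terms of $N$ are complete and flat over $\OO_C$. The complexes $N/p^s$ and $N$ compute the cohomology of $\mathcal F/p^s$ and of $\mathcal F$.

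On each affine open of the cover, the sections of $\mathcal I$ are the functions in $\OO^+$ which vanish on the boundary. This is Corollary \ref{approx} (1) for a dense tower of type (M); in the toroidal case we take $V=U$ and $Z=D$. By \eqref{zariski}, $N/p$ almost computes $R\Gamma(Y,j_!\LL/p)$, where we also write $\LL$ for the induced $\OO^+_Y$-module.

Choose $k$ such that $\LL^{p^k}$ is very ample on $\X$, and sections $f_0,\dots,f_r$ which define a closed immersion. By Theorem \ref{thm1}, the corresponding subspaces $Y_i$ are affinoid perfectoid. Proposition \ref{vanishing} shows that $H^i(N/p)$ is almost zero for $i>0$. Since $\m$ is flat, we get
\begin{equation}\label{first}
H^i(\m N/p\m N)=\m\otimes H^i(N/p)=0\qquad(i>0).
\end{equation}

We now pass to the special fiber. Write $\mathcal F/\m\mathcal F=\varinjlim_n\mathcal G_n\otimes\LL$, where $\mathcal G_n$ is the reduction modulo $\m$ of the structure sheaf of $\X_n$, or of its boundary ideal. Each $\mathcal G_n$ is a coherent sheaf on a projective scheme over $\overline{\mathbb F}_p$, and it is stable under Frobenius. Frobenius is injective on $\varinjlim\mathcal G_n$, and it is surjective by Theorems \ref{thm1} and \ref{mainroots}. Hence the $p^m$-th power map is a bijection
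\[
\varinjlim_nH^i(\mathcal G_n\otimes\LL)\longrightarrow\varinjlim_nH^i(\mathcal G_n\otimes\LL^{p^m}).
\]
For $i>0$ and fixed $n$, the image of $H^i(\mathcal G_n\otimes\LL)$ passes through $H^i(\mathcal G_n\otimes\LL^{p^m})$, which is zero for large $m$ by Serre vanishing. Thus
\begin{equation}\label{second}
H^i(N/\m N)=0\qquad(i>0).
\end{equation}

Consider the exact sequence of complexes
\[
0\to N/\m N\xrightarrow{\ p\ }\m N/p\m N\to N/pN\to N/\m N\to0 .
\]
By \eqref{first} and \eqref{second}, it gives $H^i(N/p)=0$ for $i>0$. By induction, $H^i(N/p^s)=0$ for all $s$, and by completeness $H^i(N)=0$. Finally, the vanishing of $H^1(N)$ gives $H^0(N)/p^s=H^0(N/p^s)$.
\end{proof}

\end{document}
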